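\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem*{nota}{Notations}
\numberwithin{equation}{section}

\title{Inverse spectral problem on the ball:\\ one Dirichlet spectrum determines a radial potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

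\begin{document}
\maketitle

\begin{abstract}
We consider the Dirichlet eigenvalues of $-\Delta+V$ on the unit ball of $\R^d$, $d\geq2$, given without angular momenta and without norming constants. We prove that they determine the mean of $V$ on almost every sphere centred at the origin, with H\"older stability, and the $L^2$ norm of $V$. Consequently, a ball carrying a radial potential is determined by its spectrum among all Lipschitz domains carrying arbitrary potentials. No smallness or smoothness is assumed. For $d=2,3$ the results hold for all real square integrable potentials, and every isospectral set is compact.
\end{abstract}

\section{Introduction}

Let $B$ be the unit ball of $\R^d$, $d\geq 2$. For a real potential $V$, consider the equation
\begin{equation}\label{eq}
\Hh(V)u:=(-\Delta+V)u=\lambda u\quad\text{in }B,\qquad u|_{\partial B}=0,
\end{equation}
and let $\lambda_1(V)\leq\lambda_2(V)\leq\cdots$ be its eigenvalues, repeated according to multiplicity. When $V(x)=q(|x|)$ and $d=3$, this problem splits into the singular operators
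\[
\Hh_\ell(q)=-\frac{d^2}{dr^2}+\frac{\ell(\ell+1)}{r^2}+q(r),\qquad r\in(0,1),\ \ell\in\N .
\]
Their spectra are mixed in the sequence $(\lambda_j(V))_{j\geq1}$. The question studied here is whether this sequence alone determines the potential.

The known results use additional data. For one fixed $\ell$, eigenvalues and norming constants determine $q$ (Carlson \cite{ca}) and are coordinates on $L^2_\R(0,1)$ (P\"oschel and Trubowitz \cite{pt}, Guillot and Ralston \cite{gr}, Serier \cite{se}). The isospectral sets of $\Hh_\ell$ are infinite dimensional. Carlson and Shubin \cite{cs} and Rundell and Sacks \cite{rs} replaced the norming constants by the spectrum of a second, known, angular momentum. Gobin, Gr\'ebert, Helffer and Nicoleau \cite{gghn} proved uniqueness near $q=0$ for some pairs of angular momenta, and global uniqueness from the separate spectra of a family $\Hh_{\ell_k}(q)$ with $\sum1/\ell_k=\infty$. In all these works the potential is known to be radial. Without symmetry, uniqueness holds if one adds the boundary data of the eigenfunctions \cite{nsu}. Two related results concern other operators. Radial wave speeds are rigid under isospectral radial deformations, under conditions on the rays \cite{hik}. Monotone radial potentials on $\R^d$ are determined by the spectra of $-h^2\Delta+V$ for all small $h$ \cite{dhv}.

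We answer the question in every dimension $d\geq 2$. If $q$ is radial and $V$ is \emph{any} potential, then
\begin{equation}\label{main}
\lambda_j(V)=\lambda_j(q)\ \text{ for all }j\quad\Longrightarrow\quad V=q .
\end{equation}
The domain carrying $V$ may even be unknown (Corollary \ref{cor-main}). For $d=2,3$ the potentials are arbitrary real $L^2$ functions, which includes the class $q\in L^2_\R(0,1)$ of \cite{se}. For $d\geq4$ we also require the Kato condition. The implication \eqref{main} follows from a statement on general potentials (Theorem \ref{thm-main}): the spherical mean and the $L^2$ norm of $V$ are spectral invariants. We also obtain a H\"older estimate from finitely many approximate eigenvalues, a reconstruction formula for bounded potentials, and the compactness of isospectral sets.

The main tool is a trace formula at the lengths of the closed billiard orbits of $B$. Reading a lower order coefficient on closed orbits is a classical idea, see Guillemin and Melrose \cite{gm} and Eskin, Ralston and Trubowitz \cite{ert}. The free trace formula of the ball is due to Balian and Bloch \cite{bb}, and its derivation by Poisson summation follows Berry and Tabor \cite{bt}; see also \cite{hik}. Detecting radial symmetry by a case of equality between invariants is in the spirit of \cite{dhv,guw}. The new point is a formula which holds for $L^2$ potentials, with a power saving and a polynomial dependence on the orbit. This uniformity is needed because the X-ray transform of a radial $L^2$ function is only in $H^{1/2}$, and has no value on a single orbit. To separate the lengths of the orbits we use a counting theorem of Habegger \cite{ha}.

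\section{The direct spectral problem}

Let $\Omega\subset\R^d$ be a bounded Lipschitz domain, and let $\Hh(V)$ carry the Dirichlet condition on $\partial\Omega$.

\begin{defn}
$\PP(\Omega)$ is the set of real $V\in L^2(\Omega)$ whose extension by zero is in the Kato class, that is
\[
\mathfrak k_V(t):=\Big\|\int_0^te^{s\Delta}|V|\,ds\Big\|_{L^\infty(\R^d)}\longrightarrow0\quad\text{as }t\to0 .
\]
\end{defn}

For $p>d/2$, H\"older's inequality gives $\mathfrak k_V(t)\leq Ct^{1-d/(2p)}\|V\|_{L^p}$. Thus $\PP(\Omega)=L^2_\R(\Omega)$ if $d\leq3$, and $\PP(\Omega)\supset L^p_\R(\Omega)$ if $d\geq4$ and $p>d/2$.

\begin{nota}
$\|\cdot\|$ is the norm of $L^2(\Omega)$. We write $\lambda_j=\lambda_j(0)$ and fix a real orthonormal basis $(e_j)$ of eigenfunctions of $\Hh(0)$. For $V\in\PP(\Omega)$ and $s\in[0,1]$, we denote by $\mu_n$ and $u_n$ the same objects for $\Hh(sV)$.
\end{nota}

We use two standard facts on the Kato class \cite[A.2, B.1]{si}. First, $V$ is form bounded with respect to $-\Delta$, with relative bound zero. Second, by the Feynman--Kac formula and Khasminskii's lemma, the heat kernel of $\Hh(sV)$ is at most $Ct^{-d/2}$ for $t\leq1$, where $C$ depends only on $d$ and on a majorant of $\mathfrak k_V$. Taking $t=1/E$, we get
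\begin{equation}\label{sup}
\sum_{\mu_n\leq E}u_n(x)^2\leq CE^{d/2},\qquad E\geq1,\quad 0\leq s\leq 1.
\end{equation}

\begin{lem}\label{lem-heat}
For $V\in\PP(\Omega)$, $\sum_je^{-t\lambda_j(V)}=\sum_je^{-t\lambda_j}+O(t^{1-d/2})$ as $t\to0$.
\end{lem}

\begin{proof}
Compute the trace of $e^{-t\Hh(V)}$ in the basis $(e_j)$. Jensen's inequality and the heat kernel bound give
\[
\sum_je^{-t\lambda_j(V)}\geq\sum_je^{-t\lambda_j}\big(1-t\langle Ve_j,e_j\rangle\big)\geq\sum_je^{-t\lambda_j}-Ct^{1-d/2}\|V\|_{L^1}.
\]
Exchanging the two operators gives the other inequality.
\end{proof}

\subsection{Linearization of traces}

For a smooth function $f$ vanishing near $+\infty$, put
\[
\Rem_V(f)=\sum_jf(\lambda_j(V))-\sum_jf(\lambda_j)-\sum_jf'(\lambda_j)\langle Ve_j,e_j\rangle .
\]
This is the remainder studied by Koplienko \cite{ko} for Hilbert--Schmidt perturbations. Let $f'[a,b]=(f'(a)-f'(b))/(a-b)$, with $f'[a,a]=f''(a)$.

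\begin{lem}\label{lem-rem}
Let $V\in\PP(\Omega)$, $E\geq1$, and let $f\in C^\infty(\R)$ vanish on $[E,\infty)$. Then
\begin{equation}\label{rem}
\Rem_V(f)=\int_0^1s\sum_{n,j}f'[\mu_n,\lambda_j]\,\langle Vu_n,e_j\rangle^2\,ds,
\end{equation}
and $|\Rem_V(f)|\leq CE^{d/2}\|f''\|_\infty\|V\|^2$.
\end{lem}

\begin{proof}
By analytic perturbation theory for forms \cite[VII.4]{ka}, the derivative of $\sum_nf(\mu_n)$ in $s$ is $\sum_nf'(\mu_n)\langle Vu_n,u_n\rangle$. The eigenfunctions are bounded, so $Vu_n$ and $Ve_j$ are in $L^2$. Parseval's identity gives
\[
\sum_nf'(\mu_n)\langle Vu_n,u_n\rangle-\sum_jf'(\lambda_j)\langle Ve_j,e_j\rangle
=\sum_{n,j}\big(f'(\mu_n)-f'(\lambda_j)\big)\langle u_n,e_j\rangle\langle Vu_n,e_j\rangle .
\]
Since $(\mu_n-\lambda_j)\langle u_n,e_j\rangle=s\langle Vu_n,e_j\rangle$, we obtain \eqref{rem}. Only the pairs with $\min(\mu_n,\lambda_j)\leq E$ contribute. For real $U\in L^2$, \eqref{sup} gives
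\begin{equation}\label{hs}
\sum_{\min(\mu_n,\lambda_j)\leq E}\langle Uu_n,e_j\rangle^2\leq\sum_{\mu_n\leq E}\|Uu_n\|^2+\sum_{\lambda_j\leq E}\|Ue_j\|^2\leq CE^{d/2}\|U\|^2,
\end{equation}
which proves the bound.
\end{proof}

\begin{lem}\label{lem-norm}
Let $V\in\PP(\Omega)$ and let $f\in C^\infty_c(-\infty,1)$. Then
\[
\lim_{E\to\infty}E^{2-d/2}\,\Rem_V\big(f(\cdot/E)\big)=\frac{c_f}2\|V\|^2,\qquad c_f=\frac1{(2\pi)^{d}}\int_{\R^d}f''(|\xi|^2)\,d\xi .
\]
\end{lem}

\begin{proof}
Fix $s$ and consider the quadratic forms
\[
Q_E(U)=E^{-d/2}\sum_{n,j}f'[\mu_n/E,\lambda_j/E]\,\langle Uu_n,e_j\rangle^2 .
\]
By \eqref{hs} they are bounded on $L^2_\R$, uniformly in $E$ and $s$. By \eqref{rem}, density and dominated convergence, it suffices to prove $Q_E(U)\to c_f\|U\|^2$ for real $U\in C_c^\infty(\Omega)$. For such $U$,
\begin{align*}
(\mu_n-\lambda_j)\langle Uu_n,e_j\rangle&=\langle u_n,(sVU-\Delta U)e_j-2\nabla U\cdot\nabla e_j\rangle\\
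&=\langle(sVU+\Delta U)u_n+2\nabla U\cdot\nabla u_n,e_j\rangle .
\end{align*}
Use the first expression when $\lambda_j\leq E$. Use the second when $\mu_n\leq E$, in which case $\|\nabla u_n\|^2\leq CE$. Parseval's identity and \eqref{sup} yield
\[
\sum_{\min(\mu_n,\lambda_j)\leq E}(\mu_n-\lambda_j)^2\langle Uu_n,e_j\rangle^2=O(E^{d/2+1}).
\]
Since $|f'[a,b]-f''(b)|\leq C|a-b|$, the Cauchy--Schwarz inequality and \eqref{hs} give
\[
Q_E(U)=E^{-d/2}\sum_jf''(\lambda_j/E)\|Ue_j\|^2+O(E^{-1/2}).
\]
This tends to $c_f\|U\|^2$ by the interior local Weyl law for $\Hh(0)$.
\end{proof}

\subsection{Spectral data on the ball}

From now on $\Omega=B$, unless stated otherwise.

\begin{nota}
A radial function is identified with its profile $q(r)$, extended by zero for $r>1$; $\|q\|$ is still its norm in $L^2(B)$. We denote by $\overline V(r)$ the mean of $V$ on the sphere $|x|=r$. The map $V\mapsto\overline V$ is the orthogonal projection onto radial functions. We fix $\chi\in C_c^\infty(1,2)$ with $\int\chi(u)u^{d-3/2}du=1$, and for $L,\Lambda\geq1$ we put
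\[
w(\omega)=\chi(\omega/\Lambda)e^{-iL\omega},\qquad T_{L,\Lambda}(V)=\sum_jw(\sqrt{\lambda_j})\,\langle Ve_j,e_j\rangle .
\]
\end{nota}

The eigenspaces of $\Hh(0)$ are invariant under rotations, so $\sum_jf'(\lambda_j)e_j^2$ is radial. Hence
\begin{equation}\label{rot}
\sum_jf'(\lambda_j)\langle Ve_j,e_j\rangle=\sum_jf'(\lambda_j)\langle\overline Ve_j,e_j\rangle .
\end{equation}
Apply Lemma \ref{lem-rem} to
\begin{equation}\label{deff}
f(\lambda)=-\int_{\max(\lambda,0)}^\infty w(\sqrt\mu)\,d\mu .
\end{equation}
Here $E=4\Lambda^2$, $|f'|\leq C$ and $|f''|\leq CL/\Lambda$. By \eqref{sup}, at most $C\Lambda^d$ eigenvalues lie below $E$. We obtain the following.

\begin{coro}\label{cor-lin}
For $V,W\in\PP(B)$ and $L,\Lambda\geq1$,
\[
|T_{L,\Lambda}(\overline V-\overline W)|\leq CL\Lambda^{d-1}+C\sum_{j\leq C\Lambda^d}|\lambda_j(V)-\lambda_j(W)| ,
\]
where $C$ depends only on $d$ and on majorants of $\|V\|$, $\|W\|$, $\mathfrak k_V$, $\mathfrak k_W$.
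\end{coro}

The next section shows that $T_{L,\Lambda}$ has a leading term of the larger order $\Lambda^{d-1/2}$ when $L$ is the length of a suitable closed orbit.

\section{Transformation operator and closed orbits}

\subsection{The Abel transform}

The Bessel orders which occur on $B$ are $\nu\in\mathcal N=\frac{d-2}2+\N$, where $\N=\{0,1,\dots\}$. The transformation operators of \cite{gr,rs,se} change $J_\nu^2$ into a trigonometric function, but they depend on $\nu$. We need all orders at once, and use instead
\[
Rq(y)=\int_\R q\big(\sqrt{y^2+u^2}\big)\,du=2\int_{|y|}^\infty\frac{q(r)\,r\,dr}{\sqrt{r^2-y^2}} .
\]
We write $\widehat F(\xi)=\int F(y)e^{-iy\xi}dy$.

\begin{lem}\label{lem-abel}
Let $q\in L^2(B)$ be radial, $0<a<1$ and $q_a=q\,\mathbf 1_{r>a}$.
\begin{enumerate}[(i)]
\item $Rq_a=Rq$ on $(a,\infty)$, and $\|Rq_a\|_{H^{1/2}(\R)}\leq Ca^{1-d/2}\|q\|$.
\item If $Rq=0$ a.e. on $(0,1)$, then $q=0$.
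\item Let $F(y)=(\operatorname{sgn}y)^dRq_a(y)$. For $\nu\in\mathcal N$ and $\omega>0$,
\begin{equation}\label{transf}
\int_a^1q(r)J_\nu(\omega r)^2\,r\,dr=\frac1{2\pi^2}\int_{-\pi/2}^{\pi/2}e^{2i\nu s}\,\widehat F(2\omega\sin s)\,ds .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) The function $\widehat{Rq_a}$ is the profile of the Fourier transform of $q_a(|\cdot|)$ on $\R^2$. So $\|\widehat{Rq_a}\|_\infty^2$ and $\int|\xi|\,|\widehat{Rq_a}|^2d\xi$ are at most $C\int|q_a|^2r\,dr\leq Ca^{2-d}\|q\|^2$.

(ii) Fubini's theorem gives $\int_r^1Rq(y)(y^2-r^2)^{-1/2}y\,dy=\pi\int_r^1q(t)t\,dt$.

(iii) Insert \eqref{neumann} and regard $(r,\phi)$ as polar coordinates in the half plane $y=r\sin\phi>0$. The left side becomes
\[
\frac1{2\pi^2}\int_{-\pi/2}^{3\pi/2}e^{2i\nu s}\int_0^1Rq_a(y)e^{-2i\omega y\sin s}\,dy\,ds .
\]
On the second half of the interval, translate $s$ by $\pi$ and use $e^{2i\pi\nu}=(-1)^d$.
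\end{proof}

\subsection{Lengths of closed orbits}

For integers $1\leq k\leq m/2$, the billiard orbits with $m$ reflections and winding number $k$ have length
\[
L_{m,k}=2m\sin(\pi k/m).
\]
Their chords lie at distance $\cos(\pi k/m)$ from the centre. We have
\begin{equation}\label{len}
4k\leq L_{m,k}\leq2m,\qquad 0\leq2\pi k-L_{m,k}\leq\frac{\pi^3k^3}{3m^2}.
\end{equation}

\begin{defn}
A pair $(m,k)$ with $1\leq k<m/2$ is \emph{$D$-isolated} if $m\leq D$ and $L_{m,k}$ is at distance at least $1/D$ from $2\Z$, from $2\pi\Z$, and from every $L_{m',k'}$ with $1\leq k'\leq m'/2$ and $(m',k')\neq(m,k)$.
\end{defn}

\begin{lem}\label{lem-isol}
\begin{enumerate}[(i)]
\item If $m$ is an odd prime and $1\leq k<m/2$, then $(m,k)$ is $D$-isolated for all large $D$.
\item There is an absolute constant $A\geq1$ such that, as $m\to\infty$, the pair $(m,k)$ is $m^A$-isolated for all but $O(\sqrt m)$ integers $k\in[1,m/2)$.
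\end{enumerate}
\end{lem}

Part (ii) rests on the following case of Habegger's theorem \cite[Theorem 2]{ha}. The height of a rational point is the largest absolute value of the numerators and denominators of its reduced coordinates. Distances are taken in the maximum norm.

\begin{quote}
\emph{Let $X$ be the zero set, in a compact box of $\R^n$, of a function which is real analytic on $\R^n$. Let $X^{\rm alg}$ be the union of the connected semi-algebraic subsets of $X$ of positive dimension. For each $\epsilon>0$ there are $c,\lambda\geq1$ such that, for all $H\geq1$, at most $cH^\epsilon$ rational points of height at most $H$ lie at distance less than $H^{-\lambda}$ from $X$ and at least $H^{-3}$ from $X^{\rm alg}$.}
\end{quote}
(In the notation of \cite{ha}, take the structure $\R_{\rm an}$, $e=1$ and $\lambda=3/\theta$.)

\begin{proof}[Proof of the lemma]
Write $L=L_{m,k}$ and $L'=L_{m',k'}$.

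(i) By \eqref{len}, the lengths accumulate only at points of $2\pi\Z$. So it suffices to exclude equalities. Let $v$ be a valuation of $\overline{\mathbb Q}$ above $m$, with $v(m)=1$. Up to a root of unity, $2\sin(\pi k'/m')$ equals $1-\zeta$, where $\zeta=e^{2i\pi k'/m'}$. If the order of $\zeta$ is $m^l$, then $v(1-\zeta)=m^{1-l}/(m-1)$; for any other order, $v(1-\zeta)=0$. Thus $v(L)=1+1/(m-1)$. The number $L$ is algebraic and irrational, so it is not in $2\Z\cup2\pi\Z$. If $L'=L$, then $\zeta$ has order $m$. In that case $m'/m=\sin(\pi k/m)/\sin(\pi k'/m')$ is a cyclotomic unit. Hence $m'=m$ and $k'=k$.

(ii) The curves $\sin\pi x=y$ and $\sin\pi x=\pi y$ in $[0,1]^2$ contain no semi-algebraic arc. Apply the theorem with $\epsilon=1/2$ and $H=m$ to the points $(k/m,l/m)$, $0\leq l\leq m$. We obtain $A_1\geq1$ such that
\begin{equation}\label{far}
\dist(L,2\Z\cup2\pi\Z)\geq m^{-A_1}
\end{equation}
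for all but $O(\sqrt m)$ values of $k$.

Assume \eqref{far}, and let $(m',k')\neq(m,k)$ satisfy $|L-L'|<\frac12m^{-A_1}$. Then $k'/m'\neq k/m$, since otherwise $|L-L'|\geq4/m$. By \eqref{len}, $k'\leq m$ and $\frac12m^{-A_1}\leq\pi^3m^3/(3m'^2)$. So $m+m'\leq H:=m^{A_1+2}$ for large $m$. The point $(k/m,\,k'/m',\,m/(m+m'))$ has height at most $H$. Moving its last coordinate shows that it lies within $|L-L'|$ of
\[
X=\big\{(x,y,z)\in[0,\tfrac12]^2\times[0,1]:\ z\sin\pi x=(1-z)\sin\pi y\big\}.
\]
Its distance to $Y=\{xy(x-y)=0\}$ is at least $H^{-3}$. We show below that $X^{\rm alg}\subset Y$. The theorem, with $\epsilon=1/(2A_1+4)$, then implies that $|L-L'|<H^{-\lambda}$ occurs for $O(\sqrt m)$ values of $k$ only. This proves (ii).

If $X^{\rm alg}\not\subset Y$, then $X\setminus Y$ contains a non-constant analytic arc whose coordinates $x,y,z$ are algebraic functions of the parameter. Along it, $\sin\pi y/\sin\pi x=z/(1-z)$ is algebraic and non-zero. The functions $x$ and $y$ are not both constant; by symmetry, assume that $x$ is not. By Ax's theorem \cite{ax}, exponentials of algebraic functions which are distinct modulo constants are linearly independent over the algebraic functions. Hence $y=\pm x+c$ for a constant $c$, and
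\[
\frac{\sin\pi y}{\sin\pi x}=\pm\cos\pi c+\sin\pi c\,\cot\pi x .
\]
As $\cot\pi x$ is transcendental, $c\in\Z$. Since $0<x,y\leq1/2$ and $x$ is not constant, this forces $y=x$, a contradiction.
\end{proof}

\subsection{The trace formula}

Define $\kappa$ by
\[
\widehat\kappa(z)=\int\chi(u)\,u^{d-3/2}e^{-iz^2/u}\,du .
\]
This is a Schwartz function evaluated at $z^2$. So $\kappa$ is a Schwartz function, and $\int\kappa=1$. Put $\kappa_h(y)=h^{-1}\kappa(y/h)$.

\begin{prop}\label{prop-trace}
There is $C_0=C_0(d,\chi)$ with the following property. Let $(m,k)$ be $D$-isolated, with $D\geq C_0$, and let $\Lambda\geq D^{C_0}$. Put $L=L_{m,k}$, $\alpha_0=\pi k/m$, $p_0=\cos\alpha_0$ and
\[
h=\sqrt{\frac{\sin\alpha_0}{4m\Lambda}},\qquad
\gamma_{m,k}=\frac{i^m(-1)^{dk}e^{i\pi/4}}{(d-2)!}\,p_0^{d-2}\sqrt{\frac{\sin\alpha_0}{\pi m}} .
\]
Then, for every radial $q\in L^2(B)$ and every $a\in[D^{-2},p_0/2]$,
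\begin{equation}\label{trace}
\big|\Lambda^{1/2-d}\,T_{L,\Lambda}(q)-\gamma_{m,k}\,(\kappa_h*Rq_a)(p_0)\big|\leq D^{C_0}\Lambda^{-1/6}\|q\| .
\end{equation}
\end{prop}

\begin{proof}
Assume $\|q\|=1$, put $\delta=D^{-2}$, and note that $4\leq L\leq2D$. We write $X\lessapprox Y$ for $|X|\leq D^CY$. Here $C$ may depend on $d$, on $\chi$, and on the order of a derivative or an exponent $M$ when these occur. A quantity is \emph{negligible} if it is $\lessapprox\Lambda^{-M}$ for every $M$. Only finitely many such constants are used, and $C_0$ is chosen at the end.

We often use the following form of integration by parts. Let $\A\in C_c^\infty(\R)$ and let $\Phi$ be real. Assume that on the support of $\A$ we have $|\Phi'|\gtrapprox P$, $\Phi^{(l+1)}\lessapprox PQ^{-l}$ for $l\geq1$, and $\A^{(l)}\lessapprox\A_0Q^{-l}$ for $l\geq0$. Then
\begin{equation}\label{ns}
\int\A\,e^{i\Phi}\lessapprox|\operatorname{supp}\A|\,\A_0\,(PQ)^{-M}\quad\text{for every }M .
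\end{equation}

The phase $\theta(\nu,x)$, the zeros $\omega_{\nu,n}$ and the constants $c_{\nu,n}$ are defined in Section \ref{sec-bessel}. By Lemma \ref{lem-phase}, for $\delta\Lambda\leq x\leq2\Lambda$ and $0\leq p=\nu/x\leq1-\delta^2$,
\begin{equation}\label{th}
\theta_x-\sqrt{1-p^2}\lessapprox\Lambda^{-2},\quad \theta_\nu+\arccos p\lessapprox\Lambda^{-2},\quad\nabla^l\theta\lessapprox\Lambda^{1-l}\ \ (l\geq1).
\end{equation}

Let $N_\nu$ be the dimension of the space of spherical harmonics of degree $\nu-\frac{d-2}2$. For $\nu>0$ it is a polynomial in $\nu$ with leading term $2\nu^{d-2}/(d-2)!$. For a function $\Psi$ on $[0,1]$, put
\[
\K_\Psi(r)=\sum_{\nu\in\mathcal N}\sum_{n\geq1}N_\nu\,\Psi\Big(\frac\nu{\omega_{\nu,n}}\Big)\,w(\omega_{\nu,n})\,c_{\nu,n}\,J_\nu(\omega_{\nu,n}r)^2,
\]
and write $\K$ when $\Psi=1$. Only terms with $\nu,n\leq2\Lambda$ occur. Separation of variables gives $T_{L,\Lambda}(q)=\int_0^1q\,\K\,r\,dr$. Fix $\beta\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$, and set
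\[
\psi_1(p)=\beta\big((1-p)/\delta^2\big),\qquad\psi_2(p)=\beta(\Lambda^{1/3}p),\qquad\psi=1-\psi_1-\psi_2 .
\]

\medskip\noindent\emph{Step 1: the region $r\leq\delta$ is negligible.}
Let $r\leq\delta$ and $\Lambda\leq\omega\leq2\Lambda$. If $\nu\geq8\delta\Lambda$, then $\omega r\leq\nu/4$, and $|J_\nu(\omega r)|\leq2^{-\nu}$ by \eqref{small}. Since $c_{\nu,n}\leq C\Lambda^2$ by Lemma \ref{lem-zeros}, these terms are negligible.

If $\nu<8\delta\Lambda$, transform the sum over $n$ by \eqref{poisson} and insert \eqref{neumann}. We get integrals in $\omega$, indexed by $m'\in\Z$, with phases
\begin{equation}\label{ph1}
\Phi=-L\omega+2m'\theta(\nu,\omega)-2\omega r\sin\phi\sin s .
\end{equation}
Here $\Phi'=2m'-L+O(|m'|\delta^2+\delta)$. Thus $|\Phi'|\geq1/(2D)$ if $|m'|\leq2D$, and $|\Phi'|\geq|m'|/2$ otherwise. By \eqref{ns} with $P=1+|m'|$ and $Q=\Lambda$, $\K(r)$ is negligible, uniformly in $r\leq\delta$.

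By \eqref{sup} we also have $|\K(r)|\leq C\Lambda^dr^{d-2}$. The geometric mean of the two bounds gives $\K(r)\lessapprox\Lambda^{-M}r^{d/2-1}$ for every $M$. So $\int_0^\delta q\,\K\,r\,dr$ is negligible. From now on $r\geq\delta$; note that $\|q\|_{L^2(\delta,1)}\lessapprox1$.

\medskip\noindent\emph{Step 2: $\K_{\psi_1}$ is negligible.}
Fix $n$, and regard $\omega=\omega_{\nu,n}$ as a smooth function of $\nu$. Insert \eqref{neumann}, and split the integral in $s\in[-\pi,\pi]$ with $\beta(s/(4\delta))$. For $|s|\geq4\delta$, on the support of $\psi_1$,
\[
\nu-\omega r\sin\phi\cos s\geq\omega(1-2\delta^2-\cos4\delta)\geq\Lambda\delta^2 .
\]
The integrand is $2\pi$-periodic in $s$, so integration by parts shows that this part is negligible.

For $|s|\leq8\delta$, we sum over $\nu$ with Poisson's formula
\begin{equation}\label{poisson2}
\sum_{\nu\in\frac d2+\Z}G(\nu)=\sum_{k'\in\Z}(-1)^{dk'}\int G(\nu)e^{2i\pi k'\nu}d\nu .
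\end{equation}
Here $G=\A e^{i\Phi}$, where
\[
\A=N_\nu\,\psi_1(\nu/\omega)\,\chi(\omega/\Lambda)\,c_{\nu,n},\qquad\Phi=-L\omega+2\nu s-2\omega r\sin\phi\sin s .
\]
The support of $\A$ lies in $[\Lambda/2,2\Lambda]$. On it, Lemma \ref{lem-zeros} gives $\A^{(l)}\lessapprox\Lambda^{d-l}$, $\Phi^{(l+1)}\lessapprox\Lambda^{-l}$ and $\Phi'=-L+O(L\delta^2+\delta)$. Since $\dist(L,2\pi\Z)\geq1/D$, we have $|\Phi'+2\pi k'|\gtrapprox1+|k'|$. We conclude by \eqref{ns} with $Q=\Lambda$.

\medskip\noindent\emph{Step 3: the contribution of $\K_{\psi_2}$ is $\lessapprox\Lambda^{d-2/3}$.}
Now $\nu\leq4\Lambda^{2/3}$. For $\delta\Lambda\leq x\leq2\Lambda$, Lemma \ref{lem-phase} gives $\partial_x^l(\theta_x-1)\lessapprox\Lambda^{-2/3-l}$ for all $l\geq0$. By \eqref{poisson} and \eqref{square}, the sum over $n$ is a sum of integrals in $\omega$ with amplitudes satisfying $\A^{(l)}\lessapprox\Lambda^{-l}$, and with phases
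\[
\Phi=-L\omega+2m'\theta(\nu,\omega)+2\epsilon\,\theta(\nu,\omega r),\qquad m'\in\Z,\quad\epsilon\in\{0,\pm1\}.
\]
We have $\Phi'-(2m'+2\epsilon r-L)\lessapprox(1+|m'|)\Lambda^{-2/3}$. Let $Z$ be the set of $r\in[\delta,1]$ such that $L/2+r$ or $L/2-r$ is within $D^C\Lambda^{-2/3}$ of $\Z$, with $C$ large. Apply \eqref{ns} with $P=(1+|m'|)\Lambda^{-2/3}$ and $Q=\Lambda$. The terms with $|m'|>2D$ have a negligible sum for all $r$, and the other terms are negligible for $r\notin Z$. For $r\in Z$, each of them is $\lessapprox\Lambda$. Finally, $|Z|\lessapprox\Lambda^{-2/3}$ and the sum of the $N_\nu$ is $O(\Lambda^{2(d-1)/3})$. Hence
\[
\|\K_{\psi_2}\|_{L^2(\delta,1)}\lessapprox\Lambda^{1+2(d-1)/3-1/3}=\Lambda^{2d/3}\leq\Lambda^{d-2/3}.
\]

\medskip\noindent\emph{Step 4: reduction of the main part.}
Extend $\psi$ by zero outside $[0,1]$. Its support lies in $[\Lambda^{-1/3},1-\delta^2]$, and
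\[
\psi^{(l)}\lessapprox\Lambda^{l/3},\qquad\|\psi'\|_{L^1}\leq C,\qquad\|\psi\|_{H^2}\lessapprox\Lambda^{1/2}.
\]
Let $F(y)=(\operatorname{sgn}y)^dRq_\delta(y)$. Multiplication by $\operatorname{sgn}y$ is bounded on $H^{\sigma}(\R)$ for $0\leq\sigma<1/2$. Taking $\sigma=\frac12-\frac1{30}$, we deduce from Lemma \ref{lem-abel}(i) that
\begin{equation}\label{Fhat}
\|F\|_{L^1}\lessapprox1,\qquad\int_{|\xi|\leq4\Lambda}|\widehat F(\xi)|\,d\xi\lessapprox\Lambda^{1/30}.
\end{equation}

Transform the sum over $n$ by \eqref{poisson}. Since $\theta_x\geq\delta/2$ on the support, the phase \eqref{ph1} satisfies $|\Phi'|\geq|m'|\delta/2$ when $|m'|>D^4$. These terms have a negligible sum. In the others, insert \eqref{transf} and apply \eqref{poisson2}. The derivative of the phase in $\nu$ is $2m'\theta_\nu+2\pi k'+2s$. By \eqref{ns} with $P=|k'|$ and $Q=\Lambda^{2/3}$, the terms with $|k'|>D^5$ have a negligible sum. The number of remaining pairs $(m',k')$ is $\lessapprox1$.

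In each of them put $\nu=\omega p$ and $\xi=2\omega\sin s$. From now on $s=\arcsin(\xi/2\omega)$, and integrals in $\omega$ run over $\max(\Lambda,|\xi|/2)<\omega<2\Lambda$. Note that
\begin{equation}\label{cos}
\int\frac{d\omega}{\cos s}\leq2\Lambda .
\end{equation}
Replace $N_\nu$ by its leading term, and $\theta$ by $\omega g(p)-\pi/4$ as in Lemma \ref{lem-phase}. Up to a negligible term, $\int_\delta^1q\,\K_\psi\,r\,dr$ equals
\begin{equation}\label{sum}
\sum_{m',k'}\frac{i^{m'}(-1)^{dk'}}{2\pi^2(d-2)!}\int_{|\xi|\leq4\Lambda}\widehat F(\xi)\Big(I_{m',k'}(\xi)+O(D^C\Lambda^{d-1})\Big)d\xi,
\end{equation}
where, with $\varphi(p)=m'g(p)+(\pi k'+s)p$,
\[
I_{m',k'}(\xi)=\int w(\omega)\,\omega^{d-1}\int p^{d-2}\psi(p)\,e^{2i\omega\varphi(p)}\,dp\;\frac{d\omega}{\cos s}.
\]

The terms with $m'=0$ are negligible. Indeed, if $k'\neq0$ or $|\xi|\geq\Lambda$, then $|\pi k'+s|\geq1/4$, and \eqref{ns} applies in $p$, with $P=\Lambda$ and $Q=\Lambda^{-1/3}$. Otherwise $|s|\leq\pi/6$, the derivative of the phase in $\omega$ is $2p(s-\tan s)-L\leq-3$, and \eqref{ns} applies in $\omega$.

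Let $m'\neq0$ and put $\alpha=(\pi k'+s)/m'$. We have
\[
\varphi'(p)=m'(\alpha-\arccos p),\qquad\varphi''(p)=m'(1-p^2)^{-1/2}.
\]
On $[-1/2,1-\delta^2/2]$, all derivatives of $\varphi$ are $\lessapprox1$, and $|\varphi''|\geq1$. If $\varphi'$ has no zero in this interval, then $|\varphi'|\geq\delta^2/2$ on the support of $\psi$, and the integral in $p$ is negligible. Otherwise the zero is $\cos\alpha$. We then write $\varphi=m'\sin\alpha\pm z^2$, where $\pm$ is the sign of $m'$. The change of variable $p\mapsto z$ and its inverse have derivatives $\lessapprox1$. By Parseval's identity and the Cauchy--Schwarz inequality,
\[
\int\A(z)e^{\pm2i\omega z^2}dz=\sqrt{\frac\pi{2\omega}}\,e^{\pm i\pi/4}\A(0)+O\big(\omega^{-5/4}\|\A''\|_{L^2}\big).
\]
Here $\|\A''\|_{L^2}\lessapprox\Lambda^{1/2}$. Define $b(\alpha)=\sqrt{\sin\alpha}\,(\cos\alpha)^{d-2}\psi(\cos\alpha)$ for $0<\alpha<\pi/2$, and $b=0$ elsewhere. This function is smooth, with total variation $O(1)$. Using \eqref{cos}, we get in both cases
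\begin{equation}\label{IS}
I_{m',k'}(\xi)=\sqrt{\frac\pi{|m'|}}\,e^{\pm i\pi/4}\Lambda^{d-1/2}\Big(S_{m',k'}(\xi)+O(D^C\Lambda^{-1/4})\Big),
\end{equation}
where
\[
S_{m',k'}(\xi)=\int\chi\Big(\frac\omega\Lambda\Big)\Big(\frac\omega\Lambda\Big)^{d-3/2}\,\frac{b(\alpha)}{\cos s}\,e^{i\Phi}\,\frac{d\omega}\Lambda,\qquad\Phi=\omega(2m'\sin\alpha-L).
\]

\medskip\noindent\emph{Step 5: for $|\xi|\leq4\Lambda$,}
\begin{equation}\label{S}
S_{m',k'}(\xi)-\mathbf 1_{(m',k')=(m,k)}\;b(\alpha_0)\,e^{i\xi p_0}\,\widehat\kappa(h\xi)\lessapprox\Lambda^{-1/5}.
\end{equation}
For $|\xi|\geq\Lambda^{3/5}$ we have $\widehat\kappa(h\xi)\lessapprox\Lambda/\xi^2\leq\Lambda^{-1/5}$, so in this range it suffices to bound $S_{m',k'}$.

Suppose first that $|\xi|\geq\Lambda D^{-3}$, and take $s$ as the variable of integration. Then $|\sin s|\gtrapprox1$ and $|d\omega|/\cos s=\omega|ds|/|\sin s|$. So the new amplitude has supremum and total variation $\lessapprox1$. The phase is $\xi\rho(s)$, where
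\[
\rho(s)\sin s=m'\sin\alpha-L/2 .
\]
Apply $(1+m'^2\partial_s^2)(1+\partial_s^2)$ to this identity. We obtain
\[
(1+m'^2\partial_s^2)\big(\rho''\sin s+2\rho'\cos s\big)=-L/2 .
\]
Hence $\max_{1\leq l\leq4}|\rho^{(l)}(s)|\gtrapprox1$ at every point. Moreover $\rho^{(l)}\lessapprox1$ for $l\leq5$. We can therefore divide the range of $s$ into $\lessapprox1$ intervals, on each of which one of $|\rho'|,\dots,|\rho^{(4)}|$ is $\gtrapprox1$. Use one integration by parts if it is $|\rho'|$, and van der Corput's lemma \cite[VIII.1.2]{st} otherwise. This gives $S_{m',k'}\lessapprox|\xi|^{-1/4}\lessapprox\Lambda^{-1/4}$.

Suppose now that $|\xi|<\Lambda D^{-3}$, so that $|\tan s|\leq D^{-3}$. Since $\omega\,\partial_\omega s=-\tan s$, we have $\partial_\omega\Phi=\Theta(s)$, where
\[
\Theta(s)=2m'\sin\alpha-L-2\cos\alpha\tan s,\qquad
\Theta'(s)=2\tan s\,\Big(\frac{\sin\alpha}{m'}-\cos\alpha\tan s\Big).
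\]
In particular $\Theta(s)=\Theta(0)+O(s^2)$ and $\partial_\omega^2\Phi=O(s^2/\Lambda)$. As $s$ is small, $b(\alpha)$ vanishes unless $0\leq k'/m'\leq1/2$, which we now assume.

Let $(m',k')\neq(m,k)$. If $m'<0$ or $k'=0$, then $\Theta(0)\leq-L$. Otherwise $\Theta(0)=L_{m',k'}-L$. In both cases $|\Theta(s)|\geq1/(2D)$, and one integration by parts gives $S_{m',k'}\lessapprox\Lambda^{-1}$.

Let $(m',k')=(m,k)$. Then $\alpha=\alpha_0+s/m$, $\Theta(0)=0$ and $(\sin\alpha)/m\geq D^{-2}$. The formula for $\Theta'$ gives $\Theta(s)\geq s^2/(2D^2)$. As $|s|$ is comparable to $|\xi|/\Lambda$, one integration by parts yields $S_{m,k}\lessapprox\Lambda/\xi^2$. This proves \eqref{S} for $|\xi|\geq\Lambda^{3/5}$.

For $|\xi|<\Lambda^{3/5}$ we have $|s|\leq\Lambda^{-2/5}$. Since $1/D\leq p_0\leq1-2D^{-2}$, we have $\psi(\cos\alpha)=\psi(p_0)=1$. So $b(\alpha)/\cos s-b(\alpha_0)\lessapprox\Lambda^{-2/5}$. Taylor's formula gives
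\[
\Phi=2\omega sp_0-\frac{\omega s^2\sin\alpha_0}m+O(\Lambda|s|^3)=\xi p_0-\frac{(h\xi)^2}{\omega/\Lambda}+O(\Lambda^{-1/5}),
\]
and \eqref{S} follows from the definition of $\kappa$.

\medskip\noindent\emph{Step 6: conclusion.}
Insert \eqref{IS} and \eqref{S} in \eqref{sum}, and use \eqref{Fhat}. In the main term, the integral may be extended to all $\xi\in\R$ at a negligible cost. With Steps 1 to 3 and $\frac15-\frac1{30}=\frac16$, we get
\[
\Lambda^{1/2-d}\,T_{L,\Lambda}(q)-\gamma_{m,k}\,(\kappa_h*F)(p_0)\lessapprox\Lambda^{-1/6}.
\]
Finally, $F-Rq_a$ vanishes for $y>a$ and has $L^1$ norm $\lessapprox1$. For $y\leq a$ we have $p_0-y\geq\delta$, so $\kappa_h(p_0-y)$ is negligible. This proves \eqref{trace}.
\end{proof}

\section{The inverse spectral problem}

We can now state the main result.

\begin{thm}\label{thm-main}
Let $d\geq2$ and $V,W\in\PP(B)$.
\begin{enumerate}[(a)]
\item If $\lambda_j(V)=\lambda_j(W)$ for all $j$, then $\overline V=\overline W$ and $\|V\|=\|W\|$.
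\item The equality $\overline V=\overline W$ still holds if, for some $\sigma<1-\frac1{2d}$,
\[
\sum_{j\leq J}|\lambda_j(V)-\lambda_j(W)|=O(J^\sigma)\quad\text{as }J\to\infty .
\]
\item There is $\tau=\tau(d)>0$ such that, for all $a\in(0,1)$ and $J\geq1$,
\[
\|R\overline V-R\overline W\|_{L^2(a,1)}\leq C\Big(\frac1J+\max_{j\leq J}|\lambda_j(V)-\lambda_j(W)|\Big)^\tau .
\]
The constant $C$ depends only on $d$, $a$ and on majorants of $\|V\|$, $\|W\|$, $\mathfrak k_V$, $\mathfrak k_W$. For $d\leq3$, it is uniform on bounded sets of $L^2_\R(B)$.
\end{enumerate}
\end{thm}

By (b), two radial potentials with $\lambda_j(V)=\lambda_j(W)$ for all large $j$ are equal. The exponent $\tau$ depends on Habegger's theorem, and we do not compute it.

\begin{coro}\label{cor-main}
Let $q\in\PP(B)$ be radial. Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and $V\in\PP(\Omega)$. Assume that $-\Delta+V$ on $\Omega$ and $-\Delta+q$ on $B$ have the same Dirichlet eigenvalues, with multiplicity. Then $\Omega=x_0+B$ for some $x_0\in\R^d$, and $V(x)=q(|x-x_0|)$ almost everywhere.
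\end{coro}

\begin{proof}[Proof of the corollary]
We first recognize the domain by the classical isoperimetric argument. Brown \cite{br} proved that on a bounded Lipschitz domain
\[
\sum_je^{-t\lambda_j(0)}=(4\pi t)^{-d/2}\Big(|\Omega|-\frac{\sqrt{\pi t}}2\,|\partial\Omega|+o(\sqrt t)\Big),\qquad t\to0 .
\]
By Lemma \ref{lem-heat}, the potential does not change this expansion. So $\Omega$ has the volume and the perimeter of $B$. By the case of equality in the isoperimetric inequality, it is a translate of $B$, and we may assume $\Omega=B$. The theorem gives $\overline V=q$ and $\|V\|=\|q\|$. Hence $\|V-q\|^2=\|V\|^2-\|\overline V\|^2=0$.
\end{proof}

\begin{proof}[Proof of the theorem]
Put $q=\overline V-\overline W$. We use Lemma \ref{lem-inj} below.

(b) By Corollary \ref{cor-lin}, there is $\eta\in(0,1/6]$ such that $|T_{L,\Lambda}(q)|\leq CL\Lambda^{d-1/2-\eta}$ for all $L,\Lambda\geq1$. Let $X\to\infty$ and then $a\to0$ in Lemma \ref{lem-inj}. We get $Rq=0$ on $(0,1)$, and $q=0$ by Lemma \ref{lem-abel}(ii).

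(a) By (b), $\overline V=\overline W$. With \eqref{rot}, this gives $\Rem_V(f)=\Rem_W(f)$ for all $f\in C_c^\infty(\R)$. Apply Lemma \ref{lem-norm} to a function $f$ which is convex and not identically zero on $[0,\infty)$. Then $c_f>0$, so $\|V\|=\|W\|$.

(c) Let $\epsilon=\max_{j\leq J}|\lambda_j(V)-\lambda_j(W)|$ and $X=c\,(\epsilon+1/J)^{-1/d}$, with $c>0$ small. If $X<1$, the estimate follows from Lemma \ref{lem-abel}(i). Otherwise, for $1\leq\Lambda\leq X$, the sum in Corollary \ref{cor-lin} involves only indices $j\leq J$ and is at most $C\epsilon\Lambda^d\leq C$. Thus $|T_{L,\Lambda}(q)|\leq CL\Lambda^{d-1}$, and Lemma \ref{lem-inj} applies with $\eta=1/6$ and with $a/2$ in place of $a$.
\end{proof}

It remains to pass from the closed orbits to all chords.

\begin{lem}\label{lem-inj}
Let $0<\eta\leq1/6$. There is $\tau_0=\tau_0(d,\eta)>0$ with the following property. Let $X\geq1$ and $K>0$, and let $q$ be radial, with $\|q\|\leq K$ and
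\[
|T_{L,\Lambda}(q)|\leq KL\Lambda^{d-1/2-\eta}\qquad\text{for all }L\geq1,\ 1\leq\Lambda\leq X .
\]
Then $\|Rq\|_{L^2(2a,1)}\leq C(d,\eta,a)\,KX^{-\tau_0}$ for all $a\in(0,1/2)$.
\end{lem}

\begin{proof}
Take $K=1$ and $G=Rq_a$, so that $\|G\|_{H^{1/2}}\leq C$. We may assume that $X$ is large. Let $A$ be given by Lemma \ref{lem-isol}(ii), and let $A'\geq1$ be a large constant depending on $d$ and $\eta$. Put
\[
m=\lfloor X^{1/(2A')}\rfloor,\quad D=m^A,\quad h=m^{-A'},\quad u=\kappa_h*G,\quad p_k=\cos\frac{\pi k}m .
\]
Call $k$ \emph{good} if $(m,k)$ is $D$-isolated and $p_k\geq2a$. For good $k$, choose $\Lambda=\sin(\pi k/m)/(4mh^2)$. Then $h$ is the width which appears in Proposition \ref{prop-trace}, and $\frac12m^{2A'-2}\leq\Lambda\leq X$. Since $|\gamma_{m,k}|\geq c/m$, the proposition gives, for $A'$ large enough,
\begin{equation}\label{point}
|u(p_k)|\leq Cm\big(m\Lambda^{-\eta}+D^{C_0}\Lambda^{-1/6}\big)\leq\frac1m .
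\end{equation}

The intervals $I_k=[p_k,p_{k-1}]$ have length at most $\pi/m$. By Lemma \ref{lem-isol}(ii), those with $k$ good cover $[2a,1]$ except for a set $Z$ of measure $O(m^{-1/2})$. Let $\epsilon=1/(4A')$. The embedding of $H^{1/2+\epsilon}(0,1)$ in $C[0,1]$ gives, after scaling,
\[
\sup_{y\in I_k}|u(y)-u(p_k)|^2\leq C|I_k|^{2\epsilon}\iint_{I_k\times I_k}\frac{|u(y)-u(y')|^2}{|y-y'|^{2+2\epsilon}}\,dy\,dy' .
\]
The sum over $k$ of the right sides is at most
\[
C\|u\|^2_{H^{1/2+\epsilon}}\leq Ch^{-2\epsilon}\|G\|^2_{H^{1/2}}\leq Cm^{1/2}.
\]
With \eqref{point}, we obtain $\int_{[2a,1]\setminus Z}|u|^2\leq Cm^{-1/2}$. Since $|\widehat\kappa(z)-1|\leq C|z|^{1/2}$, we have $\|u-G\|_{L^2}\leq Ch^{1/2}$. Since $H^{1/2}(\R)\subset L^4(\R)$, we have $\int_Z|G|^2\leq C|Z|^{1/2}\leq Cm^{-1/4}$. Altogether $\|G\|_{L^2(2a,1)}\leq Cm^{-1/8}$, which is the claim with $\tau_0=1/(16A')$.
\end{proof}

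For bounded potentials, Habegger's theorem is not needed and the inversion is explicit. The formula is linear in the eigenvalues.

\begin{coro}
Let $V\in L^\infty_\R(B)$, let $m$ be an odd prime and $1\leq k<m/2$. Then
\[
R\overline V\Big(\cos\frac{\pi k}m\Big)=\lim_{\Lambda\to\infty}\frac{\Lambda^{1/2-d}}{\gamma_{m,k}}\sum_j\big(\lambda_j(V)-\lambda_j\big)\,\chi\Big(\frac{\sqrt{\lambda_j}}\Lambda\Big)\,e^{-iL_{m,k}\sqrt{\lambda_j}} .
\]
These values determine $\overline V$.
\end{coro}

\begin{proof}
Let $f$ be given by \eqref{deff}, with $L=L_{m,k}$. We have $|\lambda_j(V)-\lambda_j|\leq\|V\|_\infty$. By Taylor's formula, the sum equals $\sum_j\big(f(\lambda_j(V))-f(\lambda_j)\big)+O(\Lambda^{d-1})$. By Lemma \ref{lem-rem} and \eqref{rot}, this is $T_{L,\Lambda}(\overline V)+O(\Lambda^{d-1})$. The Abel transform of a bounded profile is bounded, and continuous on $(0,1)$. The formula therefore follows from Proposition \ref{prop-trace}, with $D$ fixed by Lemma \ref{lem-isol}(i). The points $\cos(\pi k/m)$ are dense in $(0,1)$, and Lemma \ref{lem-abel}(ii) gives the last assertion.
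\end{proof}

Our last application concerns the sets
\[
\Iso(V_0)=\{V\in L^2_\R(B):\ \lambda_j(V)=\lambda_j(V_0)\text{ for all }j\}.
\]
On general smooth domains, compactness is known for isospectral families of smooth, compactly supported potentials which are bounded in $L^\infty$ \cite{ckks}. On the ball no such assumption is needed.

\begin{thm}
Let $d\in\{2,3\}$ and $V_0\in L^2_\R(B)$.
\begin{enumerate}[(a)]
\item $\Iso(V_0)$ is a compact subset of $L^2_\R(B)$.
\item $\Iso(V_0)=\{V_0\}$ if and only if $V_0$ is radial.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Let $V_n\in\Iso(V_0)$. By Theorem \ref{thm-main}, $\|V_n\|=\|V_0\|$, so a subsequence converges weakly to some $V$. The embedding $H_0^1(B)\subset L^4(B)$ is compact. Hence $\int(V_n-V)u^2\to0$ uniformly on the unit ball of $H_0^1(B)$. By the min-max principle, $\lambda_j(V_n)\to\lambda_j(V)$ for each $j$, so $V\in\Iso(V_0)$. Then $\|V\|=\|V_0\|$, and the convergence is strong.

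(b) The set $\Iso(V_0)$ contains all rotations of $V_0$. So if it is a point, $V_0$ is radial. The converse is Corollary \ref{cor-main}.
\end{proof}

\section{Bessel functions}\label{sec-bessel}

The classical formulas below are taken from Watson \cite{wa}. For $2\nu\in\N$, Neumann's formula (\S5.43) and Bessel's integral (\S2.2) give
\begin{equation}\label{neumann}
J_\nu(x)^2=\frac1\pi\int_0^\pi J_{2\nu}(2x\sin\phi)\,d\phi=\frac1{2\pi^2}\int_0^\pi\!\!\int_{-\pi}^\pi e^{2i(\nu s-x\sin\phi\sin s)}\,ds\,d\phi .
\end{equation}
For $\nu,x>0$ we have (\S3.31)
\begin{equation}\label{small}
|J_\nu(x)|\leq\frac{(x/2)^\nu}{\Gamma(\nu+1)}\leq\Big(\frac{ex}{2\nu}\Big)^\nu .
\end{equation}

For $\nu\geq0$ and $x>0$, let $\theta(\nu,x)$ be the continuous argument of $J_\nu(x)+iY_\nu(x)$ with $\theta(\nu,0^+)=-\pi/2$. Subscripts on $\theta$ denote partial derivatives. For fixed $\nu$, $\theta=x-\nu\pi/2-\pi/4+o(1)$ as $x\to\infty$. The Wronskian relation reads $(J_\nu^2+Y_\nu^2)\theta_x=2/(\pi x)$, so that
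\begin{equation}\label{square}
J_\nu(x)^2=\frac{1+\cos2\theta}{\pi x\,\theta_x}.
\end{equation}
The $n$-th positive zero $\omega_{\nu,n}$ of $J_\nu$ is given by $\theta(\nu,\omega_{\nu,n})=(n-\frac12)\pi$. Its normalizing constant is
\[
c_{\nu,n}:=\Big(\int_0^1J_\nu(\omega_{\nu,n}r)^2r\,dr\Big)^{-1}=\frac2{J_\nu'(\omega_{\nu,n})^2}=\frac{\pi\,\omega_{\nu,n}}{\theta_x(\nu,\omega_{\nu,n})}.
\]
Poisson's formula in the variable $\theta$ therefore gives, for $G\in C_c^\infty(0,\infty)$,
\begin{equation}\label{poisson}
\sum_{n\geq1}c_{\nu,n}\,G(\omega_{\nu,n})=\sum_{m'\in\Z}(-1)^{m'}\int_0^\infty G(\omega)\,e^{2im'\theta(\nu,\omega)}\,\omega\,d\omega .
\end{equation}

Let $K_0$ be the Macdonald function. For $p>-1$ and $t\in\R$, put
\[
\E(p,t)=\int_0^\infty K_0(u)\exp\Big(-pu\,\frac{\operatorname{arsinh}(tu)}{tu}\Big)\frac{du}{\sqrt{1+t^2u^2}} .
\]
The integral formulas of \S13.73 for $J_\nu^2+Y_\nu^2$ and $J_\nu\partial_\nu Y_\nu-Y_\nu\partial_\nu J_\nu$ can be written as
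\begin{equation}\label{nich}
\theta_x=\frac\pi{\E(p,t)+\E(-p,t)},\qquad\theta_\nu=-\E(p,t)\,\theta_x,\qquad p=\frac\nu x,\quad t=\frac1{2x},
\end{equation}
for $0\leq\nu<x$. The function $\E$ is positive and even in $t$, and $\E(p,0)=\arccos p/\sqrt{1-p^2}$ for $|p|<1$. The functions $z^{-1}\operatorname{arsinh}z$ and $(1+z^2)^{-1/2}$ take values in $(0,1]$ and have bounded derivatives of all orders. Also $K_0(u)\leq Cu^{-1/2}e^{-u}$. Differentiating under the integral, we see that $\E$ is smooth and that
\begin{equation}\label{Ebound}
|\nabla^l\E(p,t)|\leq C_l(1+p)^{-C_l},\qquad-1<p\leq1,\quad|t|\leq1 .
\end{equation}

The next lemma is Debye's approximation with bounds on the derivatives.

\begin{lem}\label{lem-phase}
Let $g(p)=\sqrt{1-p^2}-p\arccos p$. For $x\geq1$ and $0\leq p=\nu/x<1$,
\[
\theta(\nu,x)=xg(p)-\frac\pi4+\varepsilon(\nu,x),\qquad|\nabla^l\varepsilon|\leq C_l(1-p)^{-C_l}x^{-1-l}\quad(l\geq0).
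\]
\end{lem}

\begin{proof}
The denominator in \eqref{nich} is bounded below for $0\leq p<1$ and $|t|\leq1$. So $\theta_x$ and $\theta_\nu$ are smooth functions of $(p,t)$, even in $t$, and each of their derivatives is bounded by a constant times a power of $(1-p)^{-1}$. At $t=0$ they equal $\sqrt{1-p^2}$ and $-\arccos p$, which are the partial derivatives of $xg(\nu/x)$. Hence $\nabla\varepsilon$ is $t^2$ times a function of $(p,t)$ with the same type of bounds. This gives the estimate for $l\geq1$. For $l=0$, integrate $\partial_x\varepsilon$ from $x$ to $\infty$ with $\nu$ fixed, using $\varepsilon(\nu,\infty)=0$.
\end{proof}

\begin{lem}\label{lem-zeros}
The functions $\omega=\omega_{\nu,n}$ and $c=c_{\nu,n}$ are smooth in $\nu\geq0$, and $\omega^2\geq\nu^2+n^2$. Uniformly in $\nu$ and $n$,
\[
\partial_\nu\omega=1+O(1-\nu/\omega),\qquad|\partial_\nu^l\omega|\leq C_l\,\omega^{1-l},\qquad|\partial_\nu^lc|\leq C_l\,\omega^{2-l}\quad(l\geq0).
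\]
\end{lem}

\begin{proof}
The min-max principle gives $\omega^2\geq\nu^2+\omega_{0,n}^2\geq\nu^2+n^2$. Thus $p=\nu/\omega$ satisfies $1-p^2\geq\omega^{-2}$. Put $\Gamma(\nu,x)=\E(\nu/x,1/(2x))$. By \eqref{nich}, $\partial_\nu\omega=\Gamma(\nu,\omega)$. By \eqref{Ebound}, $|\nabla^l\Gamma|\leq C_lx^{-l}$ for $0\leq\nu\leq x$ and $x\geq1$. Since $\E(1,0)=1$ and $\E$ is even in $t$, we have $\Gamma=1+O(1-p+x^{-2})$. The assertions on $\omega$ follow, by induction on $l$.

Next, $\E(-p,t)\leq\E(-p,0)\leq\pi\omega$, so $c=\omega\big(\E(p,t)+\E(-p,t)\big)\leq C\omega^2$. Differentiating $\theta_\nu+\Gamma\theta_x=0$ in $x$ gives $\frac d{d\nu}\log\theta_x(\nu,\omega)=-\partial_x\Gamma(\nu,\omega)$. Hence $\partial_\nu\log c=\Gamma/\omega+\partial_x\Gamma$, and the bounds on $c$ follow by induction.
\end{proof}

\end{document}
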